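\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\newtheorem{lemma}{Lemma}
\newtheorem*{theorem}{Theorem}
\newtheorem*{conjecture}{Conjecture}
\newcommand{\Mb}{\overline{M}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Logarithmic bounds for effective divisors]{Logarithmic bounds for effective divisors on $\overline{M}_g$ in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every characteristic, $\Mb_g$ has slope $(\log g)^{-2+o(1)}$. The lower bound is proved algebraically, by degeneration to a chain of elliptic curves.
\end{abstract}

\maketitle

\section{Slope}

Fix an algebraically closed field of any characteristic. For $g\geq 2$, write $\lambda$ for the Hodge class of the stack $\Mb_g$ and $\delta_i$ for the boundary classes, with $\delta_0$ the class of irreducible nodal curves. Let $s_g$ be the infimum of the slopes $\alpha/\beta_0$ of effective divisors of class
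$$\alpha\lambda-\sum_{i=0}^{\lfloor g/2\rfloor}\beta_i\delta_i,\qquad \alpha,\beta_0>0,\quad \beta_i\geq 0 .$$
For every $\epsilon>0$, we will prove
\begin{equation}\label{goal}
s_g\ \geq\ \frac{c_\epsilon}{(\log g)^{2+\epsilon}}
\end{equation}
with $c_\epsilon>0$ independent of $g$ and of the field. The exponent $2$ is optimal. Over $\mathbb C$, Bakker and Grushevsky \cite{BG} have shown by analytic methods that the slope has order $(\log g)^{-2}$. Effective cones can grow under reduction, so their lower bound does not pass to a given characteristic $p$. There the known bounds, such as Pandharipande's $\frac{60}{g+4}$ \cite{P}, have order $1/g$.

A multiple of a divisor as above yields a nonzero section $F$ of $\lambda^{\otimes a}$ which vanishes along $\delta_0$ to some order $ab$, with $b\geq\beta_0/\alpha$. We must bound $b$, and may assume $b\geq1$. By base change and semicontinuity, we may also assume the field is $\overline{\mathbb F}_p$. Every divisor class of degree $0$ on a curve is then torsion.

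The idea is to pass a unit current through the dual graph of a stable curve. On a chain of elliptic curves, the vanishing orders of $F$ at the nodes have a maximum $aK$, with $K\leq g^2$. Near the maximum, the order at a node carrying current $x$ behaves like $aKx^2$. Combining about $\log K$ loops produces a nonseparating node with almost no current. Most of the work lies in controlling the errors.

\section{Leading terms}

Pull $F$ back to $\Mb_{g,2}$, and let $\Gamma$ be a stable graph of genus $g$ with two legs. A vertex $v$ has a genus $g_v$, a moduli space $\Mb_v$, and a weight
$\chi_v=2g_v-2+\mathrm{val}(v)$.
We call $v$ rational or elliptic if $g_v$ is $0$ or $1$.

At a point of $\prod_v\Mb_v$, expand $F$ on the deformation space of the glued curve, in coordinates which include smoothing parameters $t_e$ for the edges. A real vector $n=(n_e)$ is an {\em exponent} of $\Gamma$ if some monomial of $F$ has degree at most $an_e$ in each $t_e$. The condition says that $F$ is nonzero modulo an ideal generated by powers of the $t_e$. Such an ideal has no embedded components and $\prod_v\Mb_v$ is irreducible, so the choice of point is irrelevant. Each exponent dominates one of finitely many minimal exponents. A half-edge receives the exponent of its edge, and a leg receives $0$. Two properties follow from the definition.
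\begin{enumerate}
\item[(E1)] If $\Gamma'$ contracts to $\Gamma$, the exponents of $\Gamma$ are exactly the restrictions of the exponents of $\Gamma'$.
\item[(E2)] If $e$ is nonseparating, then $n_e\geq b$.
\end{enumerate}

Let $B\to\Mb_v$ be a complete nonsingular curve which meets $M_v$. The dual graph $\Gamma_\xi$ of a singular fiber over $\xi\in B$ has edge lengths $\ell_e$, the vanishing orders of the smoothing parameters. We may insert $\Gamma_\xi$ into $\Gamma$ in place of $v$.

\begin{lemma}\label{degree}
Given an exponent $n$ and a vertex $v$, there is a dense open subset of $M_v$ with the following property. If $B$ meets it, then $n$ extends over each $\Gamma_\xi$ so that
$$\sum_\xi\sum_{e\in\Gamma_\xi}\ell_en_e\ \leq\ \lambda\cdot B+\sum_{h\in v}n_h\,\psi_h\cdot B .$$
\end{lemma}

\begin{proof}
The cotangent classes $\psi_h$ are nef in every characteristic \cite{K}, so we may assume $n$ is minimal. The coefficient of $\prod t_e^{an_e}$ in $F$ is then a well defined nonzero section of $a(\lambda+\sum n_h\psi_h)$ on $\prod_w\Mb_w$. Restrict it to general points of the factors $w\neq v$, and take the open set where the restriction is nonzero. The order of the section at $\xi$ is at least the least order on $B$ of one of its monomials. That monomial gives the extension.
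\end{proof}

We call such a curve $B$ {\em general}. On $\Mb_{1,1}$ we have $\psi=\lambda$ and $\delta_0=12\lambda$. Hence $F$ vanishes along $\delta_1$ to order at least $a(12b-1)$, and
\begin{equation}\label{tail}
n_e\geq 11b\quad\text{if $e$ cuts off a subgraph of genus $1$.}
\end{equation}

\section{Torsion}

A {\em flow} on a graph with legs assigns to each half-edge $h$ a real outflow $\mu_h$. The outflows sum to zero at each vertex and on each edge. {\em Heights} for the flow are real numbers $y_v$ satisfying
$$y_{v'}-y_v=\mu_h\ell_e,\qquad \ell_e>0,$$
whenever the edge $e$ leaves $v$ by $h$ and ends at $v'$. Incoming legs start at height $-\infty$ and outgoing legs end at $+\infty$. A {\em unit flow} on a graph with two legs carries $1$ from the first leg to the second.

The {\em cut} at a height $y$ containing no vertex consists of the edges and legs which cross $y$. Its {\em level} and, given an exponent, its {\em value} are
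$$j(y)=\sum_{y_v<y}\chi_v,\qquad V(y)=\sum_{e\text{ in the cut}}\frac{n_e}{|\mu_e|}.$$
At a vertex $v$, the value jumps by $P(v)=\sum n_h/\mu_h$, summed over the $h\in v$ with $\mu_h\neq0$. Let $L$ be the affine function of the level which agrees with $V$ on the lowest and highest cuts, and let $\rho$ be its derivative. Then
\begin{equation}\label{int}
\int\big(V(y)-L(j(y))\big)\,dy=-\sum_vy_v\big(P(v)-\chi_v\rho\big).
\end{equation}

Now fix an exponent of $\Gamma$, a vertex $v$, and nonzero rational outflows $\mu_h$ at $v$ with sum zero. Let $V_-$ and $V_+$ be the values of the incoming and outgoing half-edges, so $L(0)=V_-$ and $L(\chi_v)=V_+$. A curve $B\to\Mb_v$ with sections $\sigma_h$ is a {\em torsion curve} if a nonzero multiple of $\sum\mu_h\sigma_h$ is principal on the generic fiber.

\begin{lemma}\label{torsion}
For a general torsion curve, the flow extends over each $\Gamma_\xi$, with heights for the lengths $\ell_e$ normalized by $\sum_w\chi_wy_w=0$. If $w(h)\in\Gamma_\xi$ is the vertex carrying $h$, then
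\begin{equation}\label{psi}
\mu_h\,\psi_h\cdot B=\sum_\xi y_{w(h)} .
\end{equation}
The exponent extends over each $\Gamma_\xi$ so that
\begin{equation}\label{basic}
\sum_\xi\Big(\int\big(V_\xi(y)-L(j_\xi(y))\big)\,dy+\sum_{\mu_e=0}\ell_en_e\Big)\leq\lambda\cdot B .
\end{equation}
\end{lemma}

\begin{proof}
Let $C_w$ be the components of the singular fibers of the stable surface over $B$. There are normalized $y_w\in\mathbb Q$ for which $\sum\mu_h\sigma_h+\sum y_wC_w$ is numerically a multiple of the fiber. Intersecting with $\omega(\sum\sigma_h)$ shows that the multiple is zero. Intersecting with $C_w$ shows that the outflows $(y_{w'}-y_w)/\ell_e$ extend $\mu$ to a flow. Intersecting with $\sigma_h$ gives \eqref{psi}. Finally, on each $\Gamma_\xi$,
$$\sum_wy_wP(w)=\sum_{h\in v}y_{w(h)}\frac{n_h}{\mu_h}-\sum_{\mu_e\neq0}\ell_en_e .$$
So \eqref{basic} follows from \eqref{int}, \eqref{psi}, and Lemma \ref{degree}.
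\end{proof}

We record three cases with $\lambda\cdot B=0$. For a set $J$ of half-edges at $v$, split off a rational vertex carrying $J$. Give the new edge the least possible exponent $n_J$. Let $P_J$ be the jump at the new vertex, let $\mu_J=\sum_{h\in J}\mu_h$, and put
\begin{equation}\label{G}
G_J=\mu_J\big(P_J-(|J|-1)\rho\big)=\mu_J\Big(\sum_{h\in J}\frac{n_h}{\mu_h}-(|J|-1)\rho\Big)-n_J ,
\end{equation}
where $\rho=P(v)/\chi_v$. The last expression defines $G_J$ when $\mu_J=0$. Otherwise
\begin{equation}\label{Gcut}
-G_J=|\mu_J|\,\big(V_J-L(j_J)\big),
\end{equation}
where $V_J$ and $j_J$ belong to the cut between the two vertices. A fiber with this dual graph and length $\ell$ contributes at least $-\ell G_J$ to \eqref{basic}.

Let $v$ be rational of valence at least $4$. Moving the point $z$ along a fixed line gives
\begin{equation}\label{one}
\sum_{h\neq z}G_{zh}\geq0 .
\end{equation}
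Next let $I$ and its complement each contain at least two half-edges. Move the points of $I$ by general affine functions of $t$, and fix the other points in $\mathbb A^1$. Pairs collide at finite $t$, and all of $I$ collides at $t=\infty$. Hence
\begin{equation}\label{many}
G_I+\sum_{|J|=2,\ J\cap I\neq\emptyset}G_J\geq0 .
\end{equation}
Let $v$ be elliptic and trivalent. On a fixed elliptic curve, take the points $z_h+d_ht$, with $z_h$ general and with distinct integers $d_h$ satisfying $\sum\mu_hd_h=0$. The pair $J=\{h,h'\}$ collides $(d_h-d_{h'})^2$ times, counted with multiplicity. This number is proportional to $\mu_J^2$, so
\begin{equation}\label{ell}
\sum_{|J|=2}\mu_J^2\,G_J\geq0 .
\end{equation}
By continuity, these inequalities hold for all nonzero real outflows.

A cut made of two edges with flows $x$ and $1-x$ is a {\em bigon of type $x$}. Types are read modulo $1$, and we always write $\theta=x(1-x)$ for the representative $0<x<1$. For the outflows $-1,x,1-x$, inequality \eqref{ell} implies
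\begin{equation}\label{pass}
n_J+(1-3\theta)V'\leq(1-2\theta)V_-+(1-\theta)V_+ .
\end{equation}
Here $J$ is the outgoing pair. The other two splittings give bigons of type $x$ and level $1$, and $V'$ is the smaller of their values.

\section{Chains}

A {\em bridge} is an edge which separates the two legs. Its {\em position} is the genus on the side of the first leg. A {\em chain} is a sequence of bivalent elliptic vertices joined by bridges.

\begin{lemma}\label{convex}
If the exponent $n_i$ of the bridge between two bivalent elliptic vertices cannot be lowered while the others are kept fixed, then the neighboring exponents satisfy
$$n_{i-1}-2n_i+n_{i+1}\geq-1 .$$
\end{lemma}

\begin{proof}
Contract the bridge, and choose a general point $(X,z,z')$ of $M_{2,2}$. The boundary of the Satake compactification of $A_2$ has codimension $2$ \cite{FC}, so $X$ lies in a complete nonconstant one parameter family of curves of compact type. In the threefold of pairs of points on the fibers, the locus $N(z-z')\sim0$ has codimension at most $2$. It contains our point for suitable $N$, and it is finite on $X\times X$ off the diagonal. We obtain a general torsion curve $B$ of compact type with $\lambda\cdot B>0$.

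Consider the edges of the $\Gamma_\xi$ which divide the genus as $1+1$. Let $\ell$ be the total length of those which are bridges, and $\ell'$ that of the rest. By stability, every bridge of $\Gamma_\xi$ is counted in $\ell$. In genus $2$, we have $5\lambda\cdot B=\ell+\ell'$. By \eqref{basic} and \eqref{tail},
$$\ell\Big(n_i-\frac{n_{i-1}+n_{i+1}}2\Big)+11\ell'\leq\frac{\ell+\ell'}5 .$$
So $\ell>0$, and the expression in parentheses is at most $1/5$.
\end{proof}

By (E1), a bivalent vertex of genus $\gamma$ between bridges with exponents $n,n'$ can therefore be expanded into a chain with exponents at most
\begin{equation}\label{expand}
\max(n,n')+\gamma^2 .
\end{equation}

Let $n_1,\ldots,n_{g-1}$ be the lexicographically least exponent of the chain of length $g$, with $n_0=n_g=0$. Let $K=n_{i_0}$ be the largest entry. By \eqref{tail} and Lemma \ref{convex},
\begin{equation}\label{K}
11b\leq K\leq g^2 .
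\end{equation}
Suppose a graph begins with the first $i\geq1$ vertices and bridges of the chain, with exponents $n_1,\ldots,n_i$. Then a bridge in position $i+l$ has exponent at least
\begin{equation}\label{tangent}
n_i+l(n_i-n_{i-1})-l^2 .
\end{equation}
Indeed, contract the other edges, expand to the full chain, and lower to a minimal exponent. The first $i$ entries cannot change, and Lemma \ref{convex} applies. The same lemma gives $n_{i_0+l}\geq K-l^2$, so $g-i_0\geq\sqrt K$.

From now on, all graphs begin with the first $i_0$ vertices and bridges of the chain, with exponents $n_1,\ldots,n_{i_0}$. We regard bridge $i_0$ as the incoming leg of the remaining graph, and count positions and levels from there.

\begin{lemma}\label{cuts}
For a unit flow with heights, every cut of level $j$ has value at least $K-j^3$.
\end{lemma}

\begin{proof}
Since there is one source and one sink, the parts below and above a cut are connected. Contract each to a vertex.

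A cut of level $1$ is a bigon, say of type $x$. For $0\leq i\leq i_0$, consider the graph made of $i$ elliptic vertices in a chain, a trivalent rational vertex, a bigon of type $x$, and a last vertex. Let $\Phi_i$ be the least value of the bigon among exponents beginning with $n_1,\ldots,n_i$. Contract bridge $i+1$ in the graph for $\Phi_{i+1}$. By \eqref{pass},
$$n_{i+1}+(1-3\theta)\Phi_i\leq(1-2\theta)n_i+(1-\theta)\Phi_{i+1}.$$
Equivalently,
$$(1-\theta)(K-\Phi_{i+1})\leq K-n_{i+1}+(1-3\theta)(K-\Phi_i)-(1-2\theta)(K-n_i).$$
Since $0<1-3\theta\leq(1-\theta)(1-2\theta)$ and $\Phi_0\geq0$, induction gives $(1-\theta)(K-\Phi_i)\leq K-n_i$. Hence $\Phi_{i_0}\geq K$.

For a cut of level $j\geq2$ and value $V$, we use induction on $j$. We may assume the flows are rational. Let $v$ be the lower vertex and $h$ its incoming half-edge. The torsion locus through any point of $M_v$ has codimension at most $g_v$, hence dimension at least $j-1$. Choose a nonconstant general torsion curve $B$ through a point at which $h$ is not a Weierstrass point. (Such points exist in every characteristic, for example on hyperelliptic curves.) The Wronskian at $h$ gives
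$$\lambda\cdot B\leq\tbinom{g_v+1}2\,\psi_h\cdot B\leq j^2\,\psi_h\cdot B .$$
The heights on the $\Gamma_\xi$ are not all zero. Otherwise, by \eqref{psi}, the ample class $12\lambda-\delta+\sum\psi$ of \cite{C} would have degree at most $0$ on $B$. Since $w(h)$ is a lowest vertex, \eqref{psi} reads
$$\psi_h\cdot B=\sum_\xi\int_{0<j_\xi(y)<j}\frac{j-j_\xi(y)}j\,dy .$$
By \eqref{basic}, some cut of level $0<j'<j$ has a value $V'$ with
$$V'-K-\frac{j'}j(V-K)\leq j(j-j').$$
As $V'\geq K-j'^3$, we find $V-K\geq-jj'^2-j^2(j-j')\geq-j^3$.
\end{proof}

Fix an integer $s\geq1$. The letter $C$ and all implied constants will depend only on $s$. We will prove
\begin{equation}\label{main}
b\leq C(\log K)^{2+20/s}.
\end{equation}
By \eqref{K}, we may assume $K$ is large in terms of $s$.

Let $m_l$ be the least exponent of a bridge in position $l$. By \eqref{tangent}, we have $K-l^2\leq m_l\leq K$. Put $k_0=\lceil100s\log K\rceil$, so $2k_0<\sqrt K$. By averaging, there is an integer $k$ with
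\begin{equation}\label{top}
k_0<k\leq2k_0,\qquad m_k-m_{k-1}\leq k .
\end{equation}
We now also fix a bridge in position $k$ with exponent $m_k$, followed by a single vertex. The part of the graph between the two fixed bridges is the {\em window}. It has genus $k$ and two legs, with exponents $K$ and $m_k$. For a cut in the window, define
$$U=V-K+8k^3 .$$
Then $U\geq0$ by Lemma \ref{cuts}, and $U\leq8k^3$ on the legs.

\section{Bigons}

We next produce bigons of very small type whose values are under control. The first lemma creates bigons, and the second moves and adds them.

\begin{lemma}\label{create}
Split a bivalent elliptic vertex of a chain into two rational vertices joined by a bigon of type $x$. Let $o(x)$ be the minimum of $\theta(V-L(1))$ over the extensions of a given exponent. Then $\int_0^1o(x)\,dx\leq\frac1{12}$.
\end{lemma}

\begin{proof}
For a large prime $N$, let $B$ be the modular curve on which the two points differ by an element of order $N$. It is a general torsion curve. Its singular fibers have total length $12\lambda\cdot B$. By the description of the torsion points of the Tate curve, a proportion $N/(N^2-1)$ of the length belongs to bigons of each type $i/N$, for $0<i<N$. A bigon of circumference $\ell$ has height $\theta\ell$. By \eqref{basic},
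$$\frac N{N^2-1}\sum_{0<i<N}o(i/N)\leq\frac1{12}.$$
Let $N\to\infty$.
\end{proof}

Consider a bivalent vertex of genus $2$ between two bridges, with a given exponent. Let $L$ interpolate the two bridge exponents on $[0,4]$. Choose $A>0$ so that every extension to a middle bridge has exponent greater than $L(2)-A$. The vertex splits along a bigon of type $x$ in two ways, of levels $j=1$ and $j=3$. Define
$$E_j(x)=A+\min\,\theta\big(V-L(j)\big),\qquad E=\min(E_1,E_3).$$

\begin{lemma}\label{add}
\begin{enumerate}
\item[(i)] We have $0\leq E_j\leq3E$. An exponent attaining $E_j$ extends to the graph in which a middle bridge separates the bigon from the elliptic vertex, with bridge exponent at most $L(2)+8E$.
\item[(ii)] Suppose the exponent extends to the graph made of a bigon of type $x_1$, a bridge, and a bigon of type $x_2$, with $A+\theta(V-L)\leq M$ on both bigons. If $q\geq1$ is an integer and $x_2+qx_1\notin\mathbb Z$, then
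$$E(x_2+qx_1)\leq2(q^2+2)M .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Apply \eqref{pass} to an exponent attaining $E_3$, and write $L(2)+\beta$ for the resulting bridge exponent. We find
$$\theta(\beta+2A)+(1-3\theta)E_1\leq(1-\theta)E_3,\qquad\beta+2A\geq0 .$$
Reversing the flow gives the same statement with $1$ and $3$ exchanged. These inequalities give $E\geq0$ and, since $\theta\leq\frac14$, also $E_j\leq3E$. Their sum gives $\beta\leq2(E_1+E_3)$. This proves (i).

For (ii), consider stable metric graphs of genus $2$ with two legs and rational vertices, together with a basis $\gamma_1,\gamma_2$ of $H_1$. Chains of edges are paired by $\langle c,d\rangle=\sum\ell_ec_ed_e$. There is a unique unit flow $\mu$ with heights for the given lengths. It is characterized by $\langle\mu,\gamma_i\rangle=0$, and satisfies $|\mu_e|\leq1$. For $0<\tau<1$, let $\mathcal T$ be the space of such graphs for which $\mu-x_1\gamma_1-x_2\gamma_2$ is integral and
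$$\langle\gamma_1,\gamma_1\rangle=q^2+\tau,\qquad\langle\gamma_2,\gamma_2\rangle=1,\qquad w:=\langle\gamma_1,\gamma_2\rangle\in[-q,q].$$
These Gram matrices form a compact set of positive definite forms. Thus the circuits have bounded length, none can collapse, and only finitely many types of graph, basis, and flow occur.

By continuity, we may take $(x_1,x_2,\tau)$ generic. Every edge on a circuit then has nonintegral flow. Hence no edge has flow zero, and the legs lie on different vertices. By Sard's theorem and homogeneity, the four linear equations prescribing $\langle\mu,\gamma_i\rangle$ and $\langle\gamma_i,\gamma_i\rangle$ are independent at each point of $\mathcal T$. So $\mathcal T$ is a finite union of segments and rays, which parameterize trivalent graphs with $5$ edges. They meet at isolated graphs with $4$ edges. Define
$$u=\min_n\int\big(V-L(j)\big)\,dy+A\sum_e\ell_e .$$
By (E1) and \eqref{int}, the function $u$ is continuous, and is concave and piecewise linear on each segment. Only a middle bridge can become long, so $u\to\infty$ along each ray.

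A graph with $4$ edges has one vertex $v$ of valence $4$. For each of the three splittings $J$ of $v$, there is a unique direction $d_J$ preserving the four equations in which the new edge grows at unit speed. We claim
\begin{equation}\label{balance}
\sum_Jd_Jw=0,\qquad\sum_Jd_Ju\leq0 .
\end{equation}
Let $d'_J$ be the variation which moves the heights of the two new vertices at speeds $\pm\mu_J/2$ and fixes the other heights. Together, the three $d'_J$ shorten each old edge at $v$ at unit speed. For flows $c,d$ we have $\sum_Jc_Jd_J=\sum_{h\in v}c_hd_h$, so their total effect on $\langle\gamma_i,\gamma_j\rangle$ is zero. The differences $d_J-d'_J$ are variations of the old lengths. Their sum preserves the four equations, and so vanishes. We may therefore check \eqref{balance} with the $d'_J$, using one exponent which attains $u$. The total change in the integral is at most $-\sum G_J$, which is at most $0$ by \eqref{one}. The total change in length is at most $0$, since $v$ carries at most one leg. The claim is proved.

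Where $w=\pm q$, the cycles $\gamma_1\mp q\gamma_2$ and $\gamma_2$ form an orthogonal basis, with $\langle\gamma,\gamma\rangle$ equal to $\tau$ and $1$. They are therefore circuits without common edges. The graph consists of bigons of types $x_1$ and $x_2\pm qx_1$, in some order, and possibly a bridge. By (i), we have $u\geq E(x_2\pm qx_1)$ there.

Contracting the bridge in the hypothesis of (ii) gives a point of $\mathcal T$ with $w=0$ and $u\leq(q^2+2)M$. Consider its connected component. For any affine function $\varphi$, the function $u-\varphi(w)$ attains a minimum there. By concavity and \eqref{balance}, the set of minimum points is open where $|w|<q$. If the component missed $|w|=q$, every $u-\varphi(w)$ would be constant. But $w$ varies near our point. So the minimum is always attained where $|w|=q$. Taking $\varphi(\pm q)=E(x_2\pm qx_1)$, we conclude
$$E(x_2+qx_1)+E(x_2-qx_1)\leq2(q^2+2)M .\qedhere$$
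\end{proof}

A {\em necklace} is a chain in which some elliptic vertices have been replaced by bigons. Put $\eta=k^{-10}$ and $r=\lfloor k/10s\rfloor$.

\begin{lemma}\label{thin}
The window admits a necklace with $r$ bigons of distinct types $x_1,\ldots,x_r\in(\eta,2\eta)$, and an exponent for which every cut satisfies
$$U\leq\Lambda:=C\eta^{-1-2/s}.$$
\end{lemma}

\begin{proof}
Let $\nu_0=K,\nu_1,\ldots,\nu_k=m_k$ be the lexicographically least exponent of the chain in the window. By Lemma \ref{convex} and $\nu_l\geq m_l$, we have $|\nu_l-K|\leq k^2$, and the sequence $\sigma_l=\nu_l-\nu_{l-1}+l$ is nondecreasing. Hence $0\leq\sigma_l\leq5k$ for $1\leq l\leq k/2$. We can therefore choose $r$ disjoint blocks of vertices $i+1,\ldots,i+2s$ with $i\geq1$ and $\sigma_{i+2s}-\sigma_i\leq40s$.

We treat the blocks from right to left, keeping all exponents outside the current block fixed. Count levels from the start of the block, and set
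$$L_0(j)=\nu_i+\tfrac j2(\nu_i-\nu_{i-1})-4s^2 .$$
Define the {\em cost} of a bridge to be $V-L_0$, and that of a bigon to be $\theta(V-L_0)$. The initial bridges of the block cost at most $84s^2$. Since $\nu_1,\ldots,\nu_i$ are untouched, the proof of \eqref{tangent} shows that a bridge in the block never has negative cost.

Contract two adjacent members of the necklace whose outer bridges cost at most $M$, where $M\geq1$. Lemma \ref{add} applies with $A=2M$. In particular, a bigon between these bridges costs at least $-2M$. We have three operations, which leave the outer bridges unchanged.
\begin{enumerate}
\item[(a)] If all bridges cost at most $M$, an elliptic vertex can be replaced by a bigon of cost at most $3M$, for a set of types of measure at least $\frac12$. This follows from Lemma \ref{create} and the lower bound just noted.
\item[(b)] A bigon of cost at most $M$ can be exchanged with an adjacent elliptic vertex. The new costs are $O(M)$, by Lemma \ref{add}(i).
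\item[(c)] Adjacent bigons of types $x,x'$ and costs at most $M$ can be replaced by an elliptic vertex and a bigon of type $x'+qx\notin\mathbb Z$. The new costs are $O(q^2M)$, by Lemma \ref{add}.
\end{enumerate}

Apply (a) to the $2s$ vertices in turn. By Fubini's theorem, the tuples of types $(t_1,\ldots,t_{2s})$ obtainable at cost $C$ form a set of measure at least $4^{-s}$. Let $R=\lceil5\eta^{-1/s}\rceil$. The $R^s$ functions
$$\sum_{l=1}^s(t_{2l}+q_lt_{2l-1}),\qquad1\leq q_l\leq R,$$
from $(\mathbb R/\mathbb Z)^{2s}$ to $\mathbb R/\mathbb Z$ are uniformly distributed and pairwise independent. By Chebyshev's inequality, they all miss $(\eta,2\eta)$ on a set of measure at most $1/(R^s\eta)<4^{-s}$. Choose an obtainable tuple, linearly independent together with $1$ over $\mathbb Q$, for which one of the sums lies in $(\eta,2\eta)$.

Apply (c) with $q=q_l$ to the $s$ disjoint pairs. The costs are now at most $CR^2$. Add the $s$ resulting bigons by (b) and by (c) with $q=1$. The number of steps depends only on $s$, so the costs remain at most $CR^2$. The block now contains one bigon, of type in $(\eta,2\eta)$. Since $L_0\leq K+k^2$ and $\theta\geq\eta/2$, the bound on $U$ follows. A small perturbation makes the types distinct.
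\end{proof}

We fix $\Lambda$, and may assume $\eta\Lambda\geq1$.

\section{Strands}

Put $H=100k$ and $T=k^5$. A {\em configuration} is a graph in the window, with a nowhere zero unit flow and heights, satisfying three conditions:
\begin{enumerate}
\item[(1)] the heights are distinct integers in $[-3T,3T]$,
\item[(2)] the legs lie on an ascending path, the {\em trunk}, and the numbers $|\mu_e|$ for the edges off the trunk have sum at most $4k\eta$,
\item[(3)] each vertex of the trunk is rational, or elliptic and bivalent.
\end{enumerate}
A configuration has at most $2k$ vertices. It is {\em central} if the heights lie in $[-T,T]$. For any graph in the window with a unit flow and heights in $[-4T,4T]$, we now write
$$u=\min_n\int_{-4T}^{4T}U(y)\,dy\ \geq0 .$$
An exponent attaining the minimum is {\em optimal}. For a fixed exponent, the integral is
\begin{equation}\label{linear}
\text{const}-\sum_vy_vP(v).
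\end{equation}

A {\em strand} is an edge off the trunk with both ends on the trunk. Choose a strand of a configuration, with flow at most $2\eta$ and height between $H$ and $2H$. Its ends can slide along the trunk and its legs. We detach an end, erase any bivalent rational vertex left behind, and attach the end at a new height. Only the flows on the trunk change.

We will either translate both ends by $t$ within $[-4T,4T]$, or move one end by $t$ with $|t|\leq H/2$. Let $f(t)$ be the resulting value of $u$. By (E1) and \eqref{linear}, $f$ is continuous and piecewise linear. It is concave except at the times, at most $4k$ in number, when a moving end meets a fixed vertex.

Suppose exactly one moving end $z$ does so at time $t$. Let $v$ be the resulting vertex. Denote its incoming and outgoing half-edges on the trunk by $-$ and $+$. Choose any optimal exponent, and let $U_-$ and $U_+$ be the values of $U$ just below and above $v$. By \eqref{linear},
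\begin{equation}\label{jump}
f'(t+)-f'(t-)\ \leq\ \kappa_z:=P_{z-}-P_{z+}.
\end{equation}

\begin{lemma}\label{crude}
We have $\kappa_z\leq Ck\eta(U_-+U_+)$. If $v$ is elliptic and no other edge off the trunk reaches its height, then $\kappa_z\leq C\eta(U_-+U_+)$.
\end{lemma}

\begin{proof}
The splittings $\{z,-\}$ and $\{z,+\}$ give cuts with
$$U_{z-}=U_-+P_{z-},\qquad U_{z+}=U_+-P_{z+}.$$
Their levels within $v$ are $1$ and $\chi_v-1$. Write \eqref{one} or \eqref{ell} in terms of cuts by \eqref{Gcut}, discarding terms with $\mu_J=0$. Our two cuts have coefficients between $1-Ck\eta$ and $1$. The other cuts have $U\geq0$, and their coefficients total at most $Ck\eta$. Hence
\begin{equation}\label{sub}
(1-Ck\eta)(U_{z-}+U_{z+})\leq(1+Ck\eta)(U_-+U_+).
\end{equation}
Since $\kappa_z=U_{z-}+U_{z+}-U_--U_+$, the first bound follows. In the second case, $k\eta$ may be replaced by $\eta$ throughout.
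\end{proof}

The cuts adjacent to $v$ have height at least $1$, so $U_\pm\leq f(t)$. On any interval, the sum $\Sigma$ of the upward jumps of $f'$ therefore satisfies
\begin{equation}\label{Sigma}
\Sigma\leq Ck^2\eta\max f .
\end{equation}

\begin{lemma}\label{translate}
In a translation during which the two ends never meet fixed vertices simultaneously, the downward jumps of $f'$ total at most $\Sigma+k+1$. If $f(0)\leq4rH\Lambda$, any translation changes $u$ by $O(H\Lambda/k^2)$.
\end{lemma}

\begin{proof}
When the strand is below all other vertices, raising it lengthens the incoming leg and shortens a bridge in position $1$. There $f'\leq K-m_1\leq1$. When the strand is above all other vertices, $f'\geq m_{k-1}-m_k\geq-k$ by \eqref{top}. The first statement follows, and so does $|f'|\leq k+\Sigma$. By \eqref{Sigma},
$$\max f-\min f\leq8Tk+Ck^{-3}\max f ,$$
which implies the second. Simultaneous meetings are removed by perturbing the height of the strand, and the estimate passes to the limit.
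\end{proof}

\section{Calculation}

We will gather many strands at one vertex, improve Lemma \ref{crude} for them, and apply \eqref{many}.

A configuration {\em contains} $S\subset\{1,\ldots,r\}$ if it has a strand of flow $x_i$ and height $H+i$ for every $i\in S$. Let $W(S)$ be the infimum of $u$ over the central configurations containing $S$. The necklace of Lemma \ref{thin}, with bridges of height $1$, shows
$$0\leq W(S)\leq3rH\Lambda .$$
Choose $S$ to minimize $W(S)-6H\Lambda|S|$. Then $|S|\geq r/2$, and
\begin{equation}\label{stable}
u\geq W(S)-12H\Lambda
\end{equation}
for every central configuration containing all but at most two elements of $S$.

The $2^{|S|}$ subset sums of the $x_i$, $i\in S$, lie in $[0,2r\eta]$. Since $|S|\geq4\log K$ and $r\leq\sqrt K$, there are disjoint nonempty $I_+,I_-\subset S$ with
\begin{equation}\label{small}
\Big|\sum_{i\in I_+}x_i-\sum_{i\in I_-}x_i\Big|\leq\frac\eta K .
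\end{equation}

Take a central configuration containing $S$ with $u\leq W(S)+1$. Translate the strands of $S$ one at a time, so that those of $I_+$ end at a vertex $v_0$ of height $-2T$ and the others begin at $v_0$. By Lemma \ref{translate}, $u$ changes by $O(H\Lambda/k)$ in all. The rest of the graph now lies beyond a bridge of height at least $T/2$. For an optimal exponent, this bridge has $U\leq8rH\Lambda/T$. Contract the rest to a vertex and expand it into a chain. By \eqref{expand}, the new bridges have $U\leq8rH\Lambda/T+9k^3$.

Finally, shift $v_0$ and its strands so that $v_0$ has height $0$, and place the elliptic vertices at heights $10H,20H,\ldots$. The bridges and legs contribute $O(H\Lambda/k^2)$ to $u$. We obtain a central configuration $Y$ containing $S$ with $u(Y)\leq W(S)+H\Lambda/2$.

Translate one strand of $Y$. By Lemma \ref{translate},
\begin{equation}\label{near}
f(t)\leq W(S)+H\Lambda\leq4rH\Lambda
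\end{equation}
for all $t$. The height $H+i$ of the strand is not a difference of heights of fixed vertices, so the ends never meet fixed vertices simultaneously. Consider a meeting of an end $z$ with a vertex $v$, and any optimal exponent. We claim
\begin{equation}\label{fine}
\kappa_z\leq C\chi_v\eta\Lambda .
\end{equation}

Suppose first that $v$ is elliptic. Split $v$ along $\{z,-\}$ and give the new cut height $1$. By \eqref{sub}, it has $U\leq2(U_-+U_+)$. Shorten each of the two adjacent cuts by $H-1$, lengthening the outgoing leg. The result is a central configuration containing all of $S$ except perhaps the moving strand. By \eqref{stable} and \eqref{near},
$$(H-3)(U_-+U_+)\leq13H\Lambda+16Hk^3 .$$
Now \eqref{fine} follows from the second part of Lemma \ref{crude}.

Suppose $v$ is rational, so the graph at the meeting is a central configuration. Let $z'$ be any end of a strand at $v$, let $h$ be another half-edge at $v$, and let $J=\{z',h\}$. We first show
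\begin{equation}\label{force}
\sgn(\mu_J)\,P_J\leq60\Lambda .
\end{equation}
Choose an unoccupied integer height $y_v+\sgn(\mu_J)\,d$ with $H/4\leq d\leq H/2$. If $h$ belongs to a strand, split $v$ along $J$ and put the new vertex at that height. By \eqref{linear}, $u$ drops by at least $d\,\sgn(\mu_J)P_J$. Only two strands are lost, so \eqref{stable} and \eqref{near} give \eqref{force}. If $h$ lies on the trunk, slide $z'$ alone to that height. Were \eqref{force} false, $u$ would initially fall at a rate greater than $60\Lambda$. While $u$ falls, the upward jumps of its derivative total at most $\Lambda$ by \eqref{Sigma}. So $u$ would drop by at least $59H\Lambda/4$, contrary to \eqref{stable} and \eqref{near}.

Lemma \ref{crude} gives $P_{z'-}-P_{z'+}\leq\Lambda$. Together with \eqref{force}, we obtain $|P_{z'\pm}|\leq61\Lambda$. Also $\rho=P(v)/\chi_v$ is $O(\Lambda)$. Indeed, if $v\neq v_0$, then $v$ has just two strand ends $z,z'$, and $P(v)=P_{z+}+P_{z'-}$. If $v=v_0$, the adjacent cuts have height at least $H$, so $U_\pm\leq4r\Lambda$, while $\chi_v=|S|\geq r/2$.

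Each strand has flow at most $2\eta$. The numbers $\mu_z+\mu_+$ and $-(\mu_z+\mu_-)$ lie in $[\frac12,1]$ and differ by $O(\chi_v\eta)$. By \eqref{G}, we conclude
\begin{align}
G_{zh}&\leq C\eta\Lambda\qquad\text{for $h$ off the trunk},\label{pair}\\
G_{z-}+G_{z+}&=-|\mu_z+\mu_-|\,\kappa_z+O(\chi_v\eta\Lambda).\label{trunk}
\end{align}
Substituting in \eqref{one} proves \eqref{fine}.

The weights $\chi_v$ of all the meetings have sum $O(k)$. By \eqref{jump} and \eqref{fine}, we have $\Sigma\leq Ck\eta\Lambda$. By Lemma \ref{translate}, the downward jumps of $f'$ are also at most $Ck\eta\Lambda$. Now fix one optimal exponent of $Y$. Applying \eqref{jump} at $t=0$ to each strand in turn, we find
$$\kappa_z\geq-Ck\eta\Lambda$$
for every strand end $z$ at $v_0$. By \eqref{trunk}, $G_{z-}+G_{z+}\leq Ck\eta\Lambda$.

Let $I$ be the set of ends at $v_0$ of the strands in $I_+\cup I_-$. The last bound, \eqref{pair}, and \eqref{many} give
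$$-G_I\leq Ck^2\eta\Lambda .$$
By \eqref{small}, we have $|\mu_I|\leq\eta/K$. The sum $\sum_{h\in I}n_h/|\mu_h|$ is at most the total value of the two cuts adjacent to $v_0$, which is at most $2K+8r\Lambda$. So \eqref{G} yields $n_I\leq Ck^2\eta\Lambda$. The edge created by splitting along $I$ is nonseparating, since the other ends of the strands lie on the trunk. By (E2),
$$b\leq n_I\leq Ck^2\eta^{-2/s}=Ck^{2+20/s}.$$
We have proved \eqref{main}. As $K\leq g^2$ and $s$ is arbitrary, \eqref{goal} follows.

In the other direction, \cite[Theorem 1.1]{BG} provides effective $\mathbb Q$-divisors over $\mathbb C$ of class $\alpha\lambda-\sum\delta_i$ with $\alpha\leq C_0(\log g)^{-2}$. By semicontinuity, these classes are effective in every characteristic.

\begin{theorem}
For every $\epsilon>0$ there is a constant $c_\epsilon>0$ such that, for all $g\geq2$ and over every algebraically closed field,
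$$\frac{c_\epsilon}{(\log g)^{2+\epsilon}}\ \leq\ s_g\ \leq\ \frac{C_0}{(\log g)^2}.$$
In particular, $s_g=(\log g)^{-2+o(1)}$ uniformly in the characteristic.
\end{theorem}

The earlier algebraic approaches intersect the divisor with curves which sweep out $\Mb_g$. Hurwitz curves are used in \cite{HM} and cotangent classes in \cite{P}; see \cite{CFM} for a survey. They lead to bounds of order $1/g$. The curves used here lie in boundary strata, and each is chosen according to the leading terms of $F$ found before it.

The lower bound of \cite{BG} has no $\epsilon$, and so is stronger over $\mathbb C$. It rests on the curvature of the Hodge metric and on the Buser--Sarnak theorem about annuli in Riemann surfaces. In our argument, the logarithm comes instead from the subset sums in \eqref{small}.

\section{Other bounds}

A Siegel modular form of degree $g$ and weight $a$ pulls back to a section of $\lambda^{\otimes a}$ on $\Mb_g$, and its order along the boundary does not decrease. Hence, over any field, every Siegel modular form of slope less than $c_\epsilon(\log g)^{-2-\epsilon}$ vanishes on the Jacobian locus. Forms of slope $O(1/g)$ exist by Tai's method, as recalled in \cite{BG}.

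Since $\lambda$ is big, $t\lambda-\delta_0$ is not pseudoeffective for $t<s_g$. The duality of \cite{BDPP} holds in all characteristics \cite{FL}. So, over every algebraically closed field, $\Mb_g$ has moving curves $B$ with
$$\frac{\delta_0\cdot B}{\lambda\cdot B}=(\log g)^{-2+o(1)} .$$

We have not removed the $\epsilon$. The whole loss is the factor $\eta^{-2/s}$ in Lemma \ref{thin}.

\begin{conjecture}
There is a constant $c>0$ for which $s_g\geq c(\log g)^{-2}$ in every genus and every characteristic.
\end{conjecture}

\section{Acknowledgments}

The starting point was \cite{P}, and the upper bound in the Theorem is due to Bakker and Grushevsky. Electrical networks on dual graphs are used in Zhang's admissible pairing \cite{Z}, and graphs with flows and heights appear in tropical Hurwitz theory \cite{CJM}. Formula \eqref{psi} is a form of the boundary expression for cotangent classes on double ramification cycles \cite{BSSZ}. The function in Lemma \ref{create} is the order at infinity of a Jacobi form, introduced in \cite{GSZ}. Specialization to torsion points is used for Sturm bounds modulo $p$ in \cite{RW}. Lemma \ref{cuts} is modeled on the Koecher principle, and Lemma \ref{add} on the convexity arguments for supports of Siegel modular forms in \cite{PY}.

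\end{document}
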